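\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\fc}{\operatorname{fc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal Exponents for Perfect Hashing and List Decoding\\ from Combinatorial Degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In several extremal problems on codes of fixed length $N$ over a large alphabet of size $q$, the known upper bound has an exponent that is rounded up to an integer, while random codes reach only the unrounded exponent. The standard example is perfect hashing. The largest $t$-perfect hash family has size between $\Omega(q^{N/(t-1)})$ and $O(q^{\lceil N/(t-1)\rceil})$, and Blackburn, Etzion, Stinson and Zaverucha (2008) asked whether the larger exponent can always be attained.

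We show that it can, for all $N$ and $t$. For every $1\le k\le N$ we construct a code of size $q^{k-o(1)}$ in which any $t$ distinct codewords have total distance at least $(t-1)(N-k+1)$ from any word. These codes determine, for all parameters, the exponents of perfect hash families, separating hash families, parent-identifying codes and list-decodable codes. They also show that the cut lower bound of Alon, Efremenko and Sudakov for testing equality in a communication graph is asymptotically tight for every graph.

Our proof uses the combinatorial degeneration method of Christandl, Fawzi, Ta and Zuiddam for constructing independent sets in powers of directed hypergraphs. Orthogonal representations of graphs give a degeneration for any single forbidden pattern, but on a code that depends on the pattern. We handle all patterns with one code by taking the messages to be polynomials in the entries of the generator matrix.
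\end{abstract}

\section{Introduction}

This paper is about codes $C\subseteq[q]^N$ in which no small set of codewords agrees too often. We work in the regime where the length $N$ is fixed and the alphabet size $q$ tends to infinity, so the quantity of interest is the exponent of $q$ in $|C|$. For pairs of codewords this exponent is given by the Singleton bound and Reed--Solomon codes. For larger sets of codewords it has remained open, except under divisibility conditions and in some special cases. We determine it using \emph{combinatorial degeneration}, a tool that Christandl, Fawzi, Ta and Zuiddam~\cite{CFTZ} applied to construct corner-free sets.

\subsubsection*{Perfect hash families}

A code is \emph{$t$-perfect} if for any $t$ distinct codewords there is a coordinate in which they have $t$ different symbols. Its coordinates then form a perfect hash family of $N$ functions $C\to[q]$. Let $p_t(N,q)$ be the largest size of such a code. It is known~\cite{BW,Bla00} that
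\[
\Omega\bigl(q^{N/(t-1)}\bigr)\le p_t(N,q)\le O\bigl(q^{\lceil N/(t-1)\rceil}\bigr).
\]
There is a gap of the same form for two related notions from cryptography, separating hash families~\cite{BESZ} and parent-identifying codes~\cite{AS04,Bla03}. We recall their definitions in Section~\ref{sec:hash}.

\subsubsection*{List decoding}

A code is \emph{$(r,L)$-list-decodable} if every Hamming ball of radius $r$ contains at most $L$ codewords. Let $A_L(N,r,q)$ be the largest size of such a code, where $r$ is an integer with $0\le r<LN/(L+1)$. The generalized Singleton bound of Shangguan and Tamo~\cite{ST} and the probabilistic lower bound~\cite{GST} read
\[
\Omega\bigl(q^{N-(L+1)r/L}\bigr)\le A_L(N,r,q)\le L\,q^{N-\lfloor (L+1)r/L\rfloor}.
\]
When $L$ divides $r$, generic Reed--Solomon codes attain this exponent~\cite{BGM}. Goldberg, Shangguan and Tamo~\cite{GST} studied the remaining cases and related them to open problems on sparse hypergraphs.

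\subsubsection*{General paradigm: independent sets in powers of hypergraphs}

Both problems forbid certain \emph{agreement patterns}, which prescribe for each coordinate a set of codewords that share a symbol there. Suppose that we start from a small code and encode strings of messages position by position. The strings that realize a given pattern are then the edges of a strong power of a fixed directed hypergraph. We thus look for a large set that is independent in the powers of many hypergraphs at the same time.

\subsection{Are the rounded exponents the right ones?}

\begin{problem}\label{prob}
Do the following statements hold for all fixed parameters, as $q\to\infty$?
\begin{itemize}
\item $p_t(N,q)=q^{\lceil N/(t-1)\rceil-o(1)}$
\item $A_L(N,r,q)=q^{N-\lfloor (L+1)r/L\rfloor-o(1)}$
\end{itemize}
\end{problem}

The first question was raised, for separating hash families in general, by Blackburn, Etzion, Stinson and Zaverucha~\cite{BESZ}. Outside the divisible cases, the known positive answers come from variants of Behrend's construction~\cite{Beh}.

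For three codewords ($t=3$ or $L=2$) they follow from the hypergraphs of Alon and Shapira~\cite{AS06}. For hashing with exponent $2$, the bound $p_t(t,q)\ge q^{2-o(1)}$ was proved by Shangguan and Ge~\cite{SG} for $t=3,4$ and by Wei, Zhang and Ge~\cite{WZG} for all $t$. It was preceded by the result of Alon, Fischer and Szegedy~\cite{AFS} on parent-identifying codes of length four. A few more cases with exponent $2$ follow from lower bounds for the Brown--Erd\H{o}s--S\'os problem~\cite{GS,KSW}.

To our knowledge the problem was open as soon as both the exponent exceeds $2$ and the number of codewords exceeds $3$. For instance, the exponent of $p_4(7,q)$ was only known to lie between $7/3$ and $3$.

\subsection{Lower bounds for hashing and list decoding from combinatorial degeneration}

Our main result is a single family of codes that answers both questions. We write $\dist$ for the Hamming distance. Logarithms are in base $2$, and implied constants may depend on all parameters other than $q$.

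\begin{theorem}[Proved in Section~\ref{sec:code}]\label{thm:main}
Let $1\le k\le N$ and $\gamma=1/(2Nk+2)$. For every large enough $q$ there is a code $C\subseteq[q]^N$ with
\begin{equation}\label{eq:size}
|C|\ge q^k\,2^{-O((\log q)^{1-\gamma})}
\end{equation}
such that for every $t\ge2$, all distinct $c^1,\dots,c^t\in C$ and every $y\in[q]^N$,
\begin{equation}\label{eq:main}
\sum_{a=1}^t\dist(c^a,y)\ge(t-1)(N-k+1).
\end{equation}
\end{theorem}

For $t=2$, inequality~\eqref{eq:main} says that $C$ has the minimum distance of an MDS code of dimension $k$. Generic Reed--Solomon codes of dimension $k$ satisfy~\eqref{eq:main} with the smaller right-hand side $(t-1)(N-k)+1$~\cite{BGM}. The additional $t-2$ is exactly what Problem~\ref{prob} requires.

\begin{theorem}[Proved in Sections~\ref{sec:hash} and~\ref{sec:list}]\label{thm:apps}
For all fixed parameters, as $q\to\infty$:
\begin{itemize}
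\item $p_t(N,q)=q^{\lceil N/(t-1)\rceil-o(1)}$ for every $t\ge2$.
\item The largest $\{w_1,\dots,w_s\}$-separating code has size $q^{\lceil N/(u-1)\rceil-o(1)}$, where $u=\sum_iw_i$.
\item The largest code with the $w$-identifiable parent property has size $q^{\lceil N/(v-1)\rceil-o(1)}$, where $v=\lfloor(w+2)^2/4\rfloor$.
\item $A_L(N,r,q)=q^{N-\lfloor (L+1)r/L\rfloor-o(1)}$.
\end{itemize}
\end{theorem}

In all four statements the upper bound was known and our contribution is the lower bound.

We now describe the proof and the origin of its ingredients. Combinatorial degeneration goes back to Strassen's work on matrix multiplication~\cite{Str}. The observation of~\cite{CFTZ} is that a set of vertices need not be independent in order to give large independent sets in powers. It suffices to have weights on the vertices, one for each position in an edge, whose sum is zero on constant tuples and positive on edges. Hametner and Solymosi~\cite{HS} recently applied this to solution-free sets of integers.

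A counting argument, familiar from the agreement hypergraphs used in list decoding~\cite{AGL}, reduces Theorem~\ref{thm:main} to excluding all $k$-edge-connected patterns. For one such pattern, the theorem of Lov\'asz, Saks and Schrijver~\cite{LSS} on orthogonal representations provides a real linear code together with suitable quadratic weights. This step adapts an argument of Vrana and Christandl~\cite{VC}, who used it to distill GHZ states.

The main difficulty is that this code depends on the pattern. It shows already for $k=2$. If the message $(x,y)$ is encoded as $(x+\alpha_jy)_j$, then a cycle of four agreements leads to the equation $\sum_j(\alpha_j-\alpha_{j-1})y_j=0$, with indices modulo $4$. For some orderings of the cycle it has two positive and two negative coefficients. For no fixed equation of that kind is a solution-free set of size $q^{1-o(1)}$ known~\cite{Ruz,HS}.

Our solution is to leave the generator matrix undetermined. We treat its entries as variables and let the messages be polynomials in these variables. Multiplying by a variable barely enlarges the space of polynomials of high degree, so this costs almost nothing; the same fact underlies interference alignment~\cite{CJ}. Each pattern can then take a Taylor expansion around the generator matrix that suits it, and its weights are applied to the first Taylor coefficient in which the messages differ. One may view this as a polynomial analogue of Ruzsa's argument~\cite[Theorem~7.5]{Ruz} for equations that become convex modulo an integer.

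\subsection{Testing equality in communication graphs}

The same codes solve a problem in communication complexity. Each vertex of a connected graph $G$ with at least two vertices holds an $\ell$-bit string. The vertices run a deterministic protocol in which the number of bits sent along each edge is fixed in advance. All of them should accept if and only if all strings are equal. Let $\mathrm{EQ}_\ell(G)$ be the least possible total number of bits, and let
\[
\fc(G)=\min\Bigl\{\sum_ex_e:\ x\ge0,\ \sum_{e\in F}x_e\ge1\text{ for every cut }F\text{ of }G\Bigr\}.
\]
Alon, Efremenko and Sudakov~\cite{AES} showed that $\fc(G)\ell$ is a lower bound. They proved that it is asymptotically tight for Hamiltonian graphs and some other families, and left the general case open.

\begin{theorem}[Proved in Section~\ref{sec:eq}]\label{thm:eq}
For every connected graph $G$ we have $\mathrm{EQ}_\ell(G)=\fc(G)\,\ell+o(\ell)$.
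\end{theorem}

\subsection{Limits to further improvement}

In Section~\ref{sec:limits} we show that neither the exponent $k$ nor the right-hand side of~\eqref{eq:main} can be increased. We also show that the size cannot be $\Omega(q^k)$ when $2\le k<N$. We have not tried to optimize $\gamma$.

Our patterns use one group of agreeing codewords in each coordinate. If all coincidences in a coordinate are counted, one arrives at the conjectured lower bound in the Brown--Erd\H{o}s--S\'os problem~\cite{AS06,GS}, which we do not resolve.

\section{Large codes from the combinatorial degeneration method}

We first reformulate the task in terms of hypergraphs and state the degeneration method. We then construct degenerations, first for one pattern and then for all patterns on a common set of messages. Throughout the section $1\le k\le N$ are fixed.

\subsection{Agreement patterns and hypergraphs}

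\begin{definition}
A \emph{pattern} $\Pi=(U;e_1,\dots,e_N)$ consists of a finite set $U$ with $|U|\ge2$ and subsets $e_j\subseteq U$, which may repeat or be empty. An index $j$ \emph{crosses} $A\subseteq U$ if $e_j$ meets both $A$ and $U\setminus A$. The pattern is \emph{$k$-edge-connected} if every set $\emptyset\ne A\subsetneq U$ is crossed by at least $k$ indices.

A tuple $(c^a)_{a\in U}$ of words of length $N$ \emph{realizes} $\Pi$ if $c^a_j=c^b_j$ for every $j$ and all $a,b\in e_j$.
\end{definition}

Constant tuples realize every pattern. We will prove the following statement and deduce Theorem~\ref{thm:main} from it.

\begin{theorem}\label{thm:conn}
For every large enough $q$ there is a code $C\subseteq[q]^N$ satisfying~\eqref{eq:size} in which every $k$-edge-connected pattern is realized only by constant tuples.
\end{theorem}

It is convenient to index the positions in an edge by $U$. A \emph{directed hypergraph} $H=(V,E)$ is then a finite set $V$ with a set $E\subseteq V^U$ of non-constant tuples. A subset of $V$ is \emph{independent} if no edge has all its entries in it. The \emph{strong power} $H^{\boxtimes n}$ has vertex set $V^n$. A non-constant tuple $(x^a)_{a\in U}$ of strings is an edge of $H^{\boxtimes n}$ if, for every $p\in[n]$, the tuple $(x^a_p)_{a\in U}$ is constant or belongs to $E$.

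Let $V$ be a finite set of messages with encoding maps $\phi_1,\dots,\phi_N$ defined on $V$. For a pattern $\Pi$, let $H_\Pi$ be the hypergraph on $V$ whose edges are the non-constant tuples $(f^a)_{a\in U}$ with
\[
\phi_j(f^a)=\phi_j(f^b)\qquad\text{for all }j\in[N]\text{ and }a,b\in e_j.
\]
We encode a string $x\in V^n$ as the word $\phi(x)$ of length $N$ whose $j$th symbol is $(\phi_j(x_1),\dots,\phi_j(x_n))$. By construction, the edges of $H_\Pi^{\boxtimes n}$ are exactly the non-constant tuples of strings whose encodings realize $\Pi$.

\subsection{Combinatorial degeneration method}

For $z\in\R^m$ we write $z\succ0$ if $z\ne0$ and the first nonzero entry of $z$ is positive.

\begin{definition}\label{def:degen}
A \emph{degeneration} of $H=(V,E)$ is a family of maps $w_a\colon V\to\R^m$, for $a\in U$, such that
\begin{itemize}
\item $\sum_{a}w_a(v)=0$ for every $v\in V$,
\item $\sum_{a}w_a(v^a)\succ0$ for every $(v^a)_{a\in U}\in E$.
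\end{itemize}
\end{definition}

With integer weights and $m=1$, this is a combinatorial degeneration of the edge set, together with the diagonal, onto the diagonal. The next lemma is the argument of~\cite{CFTZ}, stated for vector weights and arbitrary level sets.

\begin{lemma}[Combinatorial degeneration method]\label{lem:degen}
Let $(w_a)_{a\in U}$ be a degeneration of $H$, and let $S\subseteq V^n$. Suppose that for each $a\in U$ the vector $\sum_{p=1}^nw_a(x_p)$ is the same for all $x\in S$. Then $S$ is independent in $H^{\boxtimes n}$.
\end{lemma}

\begin{proof}
Suppose that $(x^a)_{a\in U}$ is an edge with all entries in $S$, and fix any $x\in S$. Then
\[
\sum_{p=1}^n\sum_{a\in U}w_a(x^a_p)=\sum_{p=1}^n\sum_{a\in U}w_a(x_p)=0.
\]
On the left, the inner sum is $0$ if $(x^a_p)_a$ is constant, and it is $\succ0$ otherwise. The second case occurs for at least one $p$. Hence the left-hand side is $\succ0$, a contradiction.
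\end{proof}

\subsection{One pattern: weights from orthogonal representations}

A graph is \emph{$k$-connected} if it has more than $k$ vertices and remains connected after the removal of any set of fewer than $k$ vertices. We use the following theorem.

\begin{theorem}[Lov\'asz, Saks and Schrijver~\cite{LSS}]\label{thm:lss}
Let $\Gamma$ be a $k$-connected graph with vertex set $J$. There are vectors $g_j\in\R^{|J|-k}$, for $j\in J$, such that distinct non-adjacent vertices receive orthogonal vectors and any $|J|-k$ of the vectors are linearly independent.
\end{theorem}

The proof of the next lemma follows Vrana and Christandl~\cite{VC}.

\begin{lemma}\label{lem:one}
Let $\Pi=(U;e_1,\dots,e_N)$ be $k$-edge-connected. There are vectors $\tau_1,\dots,\tau_N\in\R^k$ and quadratic forms $Q_a$ on $\R^k$, for $a\in U$, with the following properties.
\begin{enumerate}
\item $\sum_aQ_a=0$.
\item If $(m^a)_{a\in U}$ is a non-constant tuple in $\R^k$ with $\ip{\tau_j}{m^a}=\ip{\tau_j}{m^b}$ for all $j$ and all $a,b\in e_j$, then $\sum_aQ_a(m^a)>0$.
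\end{enumerate}
\end{lemma}

\begin{proof}
Let $J=\{j:|e_j|\ge2\}$, and put $\tau_j=0$ for $j\notin J$. Every singleton $\{a\}$ is crossed by at least $k$ indices. So every $a\in U$ lies in at least $k$ of the sets $e_j$ with $j\in J$, and in particular $|J|\ge k$. Let $\Gamma$ be the graph on $J$ in which distinct $j,j'$ are adjacent if $e_j\cap e_{j'}\ne\emptyset$.

Suppose first that $|J|>k$. We claim that $\Gamma$ is $k$-connected. Otherwise, remove fewer than $k$ vertices so that the rest is disconnected, and let $A$ be the union of the sets $e_j$ over one component. Then $A$ is nonempty, and it is disjoint from the sets in the other components, so $A\ne U$. Only removed indices can cross $A$, which contradicts $k$-edge-connectivity. We may therefore take vectors $g_j\in\R^{|J|-k}$ from Theorem~\ref{thm:lss}. If $|J|=k$, we let all $g_j$ be the zero vector of $\R^0$.

In both cases the vectors $g_j$ span $\R^{|J|-k}$, so
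\[
K=\Bigl\{z\in\R^J:\sum_{j\in J}z_jg_j=0\Bigr\}
\]
has dimension $k$. A nonzero $z\in K$ has more than $|J|-k$ nonzero entries, and hence fewer than $k$ zero entries. Choose vectors $\tau_j\in\R^k$ such that $m\mapsto(\ip{\tau_j}{m})_{j\in J}$ is an isomorphism from $\R^k$ onto $K$. Then any $k$ of the vectors $\tau_j$ with $j\in J$ span $\R^k$.

For each ordered pair $(j,j')\in J^2$ with $e_j\cap e_{j'}\ne\emptyset$, including the pairs with $j=j'$, choose an element $a(j,j')\in e_j\cap e_{j'}$. Define
\[
Q_a(m)=\sum_{(j,j'):\ a(j,j')=a}\ip{g_j}{g_{j'}}\,\ip{\tau_j}{m}\,\ip{\tau_{j'}}{m}.
\]
Let $(m^a)_a$ be any tuple for which $\ip{\tau_j}{m^a}$ has a common value $z_j$ over $a\in e_j$, for each $j\in J$. Since $\ip{g_j}{g_{j'}}=0$ when $e_j$ and $e_{j'}$ are disjoint,
\begin{equation}\label{eq:square}
\sum_{a\in U}Q_a(m^a)=\sum_{j,j'\in J}\ip{g_j}{g_{j'}}z_jz_{j'}=\Bigl\|\sum_{j\in J}z_jg_j\Bigr\|^2\ge0.
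\end{equation}
If the tuple is constant, then $z\in K$ and~\eqref{eq:square} is zero. This proves the first property.

Conversely, suppose that~\eqref{eq:square} is zero. Then $z\in K$, so there is an $m\in\R^k$ with $z_j=\ip{\tau_j}{m}$ for all $j\in J$. For each $a$, the vector $m^a-m$ is orthogonal to $\tau_j$ for every $j\in J$ with $a\in e_j$. There are at least $k$ such indices, so $m^a=m$. Thus the tuple is constant, which proves the second property.
\end{proof}

\begin{example}
Let $k=2$ and $N=3$, and let $e_1,e_2,e_3$ be the three edges of a triangle. We can take $g_1=g_2=g_3=1$ and $\tau_1=(1,0)$, $\tau_2=(0,1)$, $\tau_3=(-1,-1)$. The total weight~\eqref{eq:square} is then $(z_1+z_2+z_3)^2$. This is the square that appears in Behrend-type constructions of corner-free sets.
\end{example}

\subsection{All patterns at once: polynomial messages}

Let $T=(T_{ji})_{j\in[N],\,i\in[k]}$ be a family of $M=Nk$ variables. The number of monomials of total degree at most $D$ in these variables is
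\[
R_D=\binom{D+M}{M}.
\]
For positive integers $D$ and $B$, let $V=V(D,B)$ be the set of tuples $f=(f_1,\dots,f_k)$ of polynomials in $T$ that have total degree at most $D$ and coefficients in $\{0,\dots,B-1\}$. Listing the coefficients identifies $V$ with $\{0,\dots,B-1\}^{kR_D}$. We encode $f$ by the polynomials
\[
\phi_j(f)=\sum_{i=1}^kT_{ji}\,f_i\qquad(j\in[N]).
\]
Each $\phi_j(f)$ has degree at most $D+1$ and coefficients in $\{0,\dots,kB-1\}$. So $\phi_j$ takes at most $(kB)^{R_{D+1}}$ values. Neither $V$ nor the maps $\phi_j$ depend on a pattern.

\begin{lemma}\label{lem:all}
For every $k$-edge-connected pattern $\Pi$, the hypergraph $H_\Pi$ on $V(D,B)$ has a degeneration $(w_a)_{a\in U}$ in which every entry of every $w_a(f)$ is a quadratic form in the coefficients of $f$.
\end{lemma}

\begin{proof}
Take $\tau_j$ and $Q_a$ from Lemma~\ref{lem:one}, and regard $\tau=(\tau_{ji})$ as a point of $\R^M$. Expand each message around $\tau$:
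\[
f=\sum_{|\mu|\le D}f[\mu]\,(T-\tau)^\mu,\qquad f[\mu]\in\R^k.
\]
Here $\mu$ runs over multi-indices. Each $f[\mu]$ is a linear function of the coefficients of $f$, and together these vectors determine $f$. List the multi-indices as $\mu_1,\dots,\mu_{R_D}$ in order of non-decreasing degree, and define
\[
w_a(f)=\bigl(Q_a(f[\mu_1]),\dots,Q_a(f[\mu_{R_D}])\bigr).
\]
The entries are quadratic forms in the coefficients of $f$. Since $\sum_aQ_a=0$, we have $\sum_aw_a(f)=0$.

Now let $(f^a)_{a\in U}$ be an edge of $H_\Pi$. Let $\mu$ be the first multi-index in the list for which the tuple $(f^a[\mu])_a$ is not constant. All entries of $\sum_aw_a(f^a)$ that precede the one indexed by $\mu$ are zero, again because $\sum_aQ_a=0$. It remains to show that the entry indexed by $\mu$ is positive.

Fix $j$ and $a,b\in e_j$, and put $h=f^a-f^b$. Because $\phi_j(f^a)=\phi_j(f^b)$, we have the polynomial identity
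\[
0=\sum_{i=1}^kT_{ji}h_i=\sum_{i=1}^k\tau_{ji}h_i+\sum_{i=1}^k(T_{ji}-\tau_{ji})h_i.
\]
By the choice of $\mu$, the expansion of $h$ around $\tau$ has no terms of degree less than $|\mu|$. The last sum therefore has no terms of degree at most $|\mu|$. Comparing the coefficients of $(T-\tau)^\mu$ gives $\ip{\tau_j}{h[\mu]}=0$.

Thus $(f^a[\mu])_a$ is a non-constant tuple that satisfies the hypothesis in the second property of Lemma~\ref{lem:one}. We conclude that $\sum_aQ_a(f^a[\mu])>0$.
\end{proof}

\subsection{Construction of the code}\label{sec:code}

The weights in Lemma~\ref{lem:all} depend on the pattern, but they are all quadratic. A single level set therefore serves for all of them.

\begin{proof}[Proof of Theorem~\ref{thm:conn}]
Let $V=V(D,B)$, with its elements viewed as column vectors of length $kR_D$. To a string $x\in V^n$ associate the matrix
\[
\Sigma(x)=\sum_{p=1}^nx_px_p^{\mathsf T}.
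\]
It has $(kR_D)^2$ entries, each an integer in $[0,nB^2)$. By the pigeonhole principle, $\Sigma$ is constant on some set $S\subseteq V^n$ with
\begin{equation}\label{eq:S}
\log|S|\ge knR_D\log B-(kR_D)^2\log(nB^2).
\end{equation}
For every quadratic form $w$ on $\R^{kR_D}$, the sum $\sum_pw(x_p)$ is a linear function of $\Sigma(x)$, so it is constant on $S$. By Lemmas~\ref{lem:all} and~\ref{lem:degen}, the set $S$ is independent in $H_\Pi^{\boxtimes n}$ for every $k$-edge-connected pattern $\Pi$.

Let $C=\phi(S)$. Then only constant tuples in $C$ realize a $k$-edge-connected pattern. The pattern with $|U|=2$ and $e_1=\dots=e_N=U$ is $k$-edge-connected because $N\ge k$. Hence $\phi$ is injective on $S$, and $|C|=|S|$. Each coordinate of $C$ uses at most $(kB)^{nR_{D+1}}$ symbols.

It remains to choose the parameters. Write $\Lambda=\log q$, recall that $\gamma=1/(2M+2)$, and set
\[
D=\lfloor\Lambda^\gamma\rfloor,\qquad B=2^D,\qquad n=\Bigl\lfloor\frac{\Lambda}{R_{D+1}\log(kB)}\Bigr\rfloor.
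\]
Then $(kB)^{nR_{D+1}}\le q$, so after renaming symbols we have $C\subseteq[q]^N$. Since $R_{D+1}\log(kB)=O(D^{M+1})=O(\Lambda^{1/2})$, we have $n\ge1$ for large $q$, and
\[
nR_{D+1}\log(kB)\ge\Lambda-O(\Lambda^{1/2}).
\]
The ratios
\[
\frac{R_D}{R_{D+1}}=\frac{D+1}{D+1+M}\qquad\text{and}\qquad\frac{\log B}{\log(kB)}=\frac{D}{D+\log k}
\]
are both $1-O(1/D)$. So the first term in~\eqref{eq:S} is at least $k\Lambda-O(\Lambda/D)$. Using $n\le\Lambda$ and $D^{2M+2}\le\Lambda$, the subtracted term is
\[
O\bigl(D^{2M}(\log\Lambda+D)\bigr)=O(D^{2M+1})=O(\Lambda/D).
\]
Therefore $\log|C|\ge k\Lambda-O(\Lambda^{1-\gamma})$, which is~\eqref{eq:size}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ be the code from Theorem~\ref{thm:conn}. Suppose that~\eqref{eq:main} fails for distinct $c^1,\dots,c^t\in C$ and a word $y$. Put $e_j=\{a\in[t]:c^a_j=y_j\}$, and for $U\subseteq[t]$ define
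\[
\wt(U)=\sum_{j=1}^N\max\{|e_j\cap U|-1,\,0\}.
\]
We have
\[
(t-1)(N-k+1)>\sum_{a=1}^t\dist(c^a,y)=\sum_{j=1}^N(t-|e_j|)\ge N(t-1)-\wt([t]),
\]
and so $\wt([t])>(k-1)(t-1)$.

Let $U\subseteq[t]$ be an inclusion-minimal nonempty set with $\wt(U)>(k-1)(|U|-1)$. Singletons have weight zero, so $|U|\ge2$. Consider the pattern $(U;e_1\cap U,\dots,e_N\cap U)$ and a set $\emptyset\ne A\subsetneq U$. An index contributes $1$ to $\wt(U)-\wt(A)-\wt(U\setminus A)$ if it crosses $A$, and $0$ otherwise. By minimality of $U$, the number of indices that cross $A$ is therefore greater than
\[
(k-1)(|U|-1)-(k-1)(|A|-1)-(k-1)(|U\setminus A|-1)=k-1.
\]
So the pattern is $k$-edge-connected. It is realized by the non-constant tuple $(c^a)_{a\in U}$, a contradiction.
\end{proof}

\begin{remark}
For a fixed loss in the exponent the code can be made explicit. Let $n$ be a multiple of $|V|$ and, as in~\cite{CFTZ}, let $S$ consist of the strings in which all messages occur equally often. Then $\Sigma$ is constant on $S$, and $|S|\ge|V|^n/(n+1)^{|V|}$. For large constants $D$ and $B$ and for $n\to\infty$, this gives codes of size $q^{k-\varepsilon}$. The orthogonal representations are needed only in the analysis.
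\end{remark}

\section{Applications, and matching upper bounds}

We now prove Theorems~\ref{thm:apps} and~\ref{thm:eq}. Where the known upper bound has a short proof, we include it.

\subsection{Perfect hashing, separating hashing and parent identification}\label{sec:hash}

\subsubsection*{Perfect hash families}

Let $k=\lceil N/(t-1)\rceil$, so that $1\le k\le N$ and $(k-1)(t-1)<N$. Take the code $C$ from Theorem~\ref{thm:main}. Suppose that $t$ distinct codewords have a repeated symbol $y_j$ in every coordinate $j$. Their total distance from $y$ is then at most
\[
N(t-2)=N(t-1)-N<(t-1)(N-k+1),
\]
contradicting~\eqref{eq:main}. Hence $C$ is $t$-perfect, and $p_t(N,q)\ge q^{k-o(1)}$.

For the upper bound, cover $[N]$ by $t-1$ blocks of size $k$. In any code, and for each block, at most $q^k$ codewords are determined by their restriction to that block. If the code has more than $(t-1)q^k$ words, then some codeword $c$ is determined by none of these restrictions. For each block choose another codeword that agrees with $c$ on it. Together with $c$ these are at most $t$ codewords, and they have a repeated symbol in every coordinate. Adding further codewords if necessary shows that the code is not $t$-perfect.

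\subsubsection*{Separating hash families}

Let $s\ge2$, let $w_1,\dots,w_s$ be positive integers, and put $u=\sum_iw_i$. A code is \emph{$\{w_1,\dots,w_s\}$-separating} if, for any pairwise disjoint sets of codewords of sizes $w_1,\dots,w_s$, there is a coordinate in which these sets use pairwise disjoint sets of symbols.

Every $u$-perfect code is separating, which gives the lower bound $q^{\lceil N/(u-1)\rceil-o(1)}$. By~\cite{BESZ}, every separating code has size $O(q^{\lceil N/(u-1)\rceil})$.

\subsubsection*{Parent-identifying codes}

A set $P\subseteq C$ is a \emph{parent set} of a word $y$ if $y_j\in\{c_j:c\in P\}$ for every $j$. For $w\ge2$, the code has the \emph{$w$-identifiable parent property} if, whenever a word has a parent set of size at most $w$, all its parent sets of size at most $w$ have a common member.

Let $v=\lfloor(w+2)^2/4\rfloor$. Staddon, Stinson and Wei~\cite{SSW} proved that every $v$-perfect code with at least $v$ words has this property. This gives the lower bound $q^{\lceil N/(v-1)\rceil-o(1)}$. Alon and Stav~\cite{AS04} and Blackburn~\cite{Bla03} proved that every code with this property has size $O(q^{\lceil N/(v-1)\rceil})$.

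\subsection{List decoding}\label{sec:list}

Let $b=\lfloor(L+1)r/L\rfloor$ and $k=N-b$. The assumption $0\le r<LN/(L+1)$ gives $1\le k\le N$. In the code from Theorem~\ref{thm:main}, any $L+1$ distinct codewords have total distance at least $L(b+1)>(L+1)r$ from any word. So they do not lie in a common ball of radius $r$, and $A_L(N,r,q)\ge q^{k-o(1)}$.

For the upper bound~\cite{ST}, note that a code with more than $Lq^k$ words contains $L+1$ words that agree in the first $k$ coordinates. Distribute the other $b$ coordinates among these words as evenly as possible. Let $y$ have the common symbols in the first $k$ coordinates, and let it copy each word on the coordinates assigned to that word. Each of the words is then at distance at most
\[
b-\lfloor b/(L+1)\rfloor=\lceil Lb/(L+1)\rceil\le r
\]
from $y$. This completes the proof of Theorem~\ref{thm:apps}.\qed

\subsection{Equality in communication graphs}\label{sec:eq}

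\begin{proof}[Proof of Theorem~\ref{thm:eq}]
We first recall the lower bound from~\cite{AES}. Fix a cut. The $2^\ell$ inputs in which all vertices hold the same string must produce different transcripts across the cut. Otherwise we could give one string to one side and another string to the other side, and every vertex would accept. So every cut carries at least $\ell$ bits, and $\mathrm{EQ}_\ell(G)\ge\fc(G)\ell$.

For the upper bound, take a rational optimal solution $x_e=n_e/k$ of the linear program that defines $\fc(G)$, with integers $n_e\ge0$ and $k\ge1$. Put $N=\sum_en_e$. List the edges of $G$ as $e_1,\dots,e_N$, with $e$ repeated $n_e$ times. This is a $k$-edge-connected pattern on the vertices of $G$, and in particular $N\ge k$.

By Theorem~\ref{thm:conn} there is a code $C\subseteq[q]^N$ with $|C|\ge2^\ell$ and $\log q=\ell/k+o(\ell)$ in which only constant tuples realize this pattern. The vertices agree on an injection from $\ell$-bit strings to $C$. For each $j$, one endpoint of $e_j$ sends the $j$th symbol of its codeword to the other endpoint, which rejects if its own $j$th symbol is different. Nobody rejects if and only if the codewords realize the pattern, that is, if and only if all inputs are equal. The protocol uses $N\lceil\log q\rceil=\fc(G)\ell+o(\ell)$ bits.
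\end{proof}

\subsection{Optimality of the main theorem}\label{sec:limits}

\begin{proposition}
Let $C\subseteq[q]^N$ and $1\le k\le N$.
\begin{enumerate}
\item If $|C|>(t-1)q^{k-1}$, then some $t$ distinct codewords have total distance at most $(t-1)(N-k+1)$ from some word.
\item If~\eqref{eq:main} holds for $t=2$, then $|C|\le q^k$.
\item If~\eqref{eq:main} holds for $t=2$ and $t=3$, and $2\le k<N$, then $|C|=o(q^k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For the first claim, take $t$ codewords that agree in the first $k-1$ coordinates, and let $y$ be one of them. The second claim is the Singleton bound.

For the third claim, fix the first $k-2$ symbols and let $C'$ be the set of codewords that begin with them. Two words of $C'$ agree in at most one of the coordinates $k-1$, $k$ and $k+1$. Projecting to these coordinates therefore gives $|C'|$ triples on $3q$ points, any two of which share at most one point.

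Suppose that three of these triples meet pairwise in three different points. These points lie in different coordinates. Let $y$ agree with all three codewords in the first $k-2$ coordinates, with two of them in each of the next three coordinates, and with one of them in the remaining coordinates. The total distance is at most $3+2(N-k-1)<2(N-k+1)$, contradicting~\eqref{eq:main}.

So no three of the triples span at most six points. The $(6,3)$-theorem of Ruzsa and Szemer\'edi~\cite{RS} states that such a triple system on $3q$ points has $o(q^2)$ triples. Summing over the $q^{k-2}$ choices of the first symbols gives the claim.
\end{proof}

\end{document}
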